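\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm,mathrsfs,hyperref}
\usepackage[T1]{fontenc}

\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{lem}[subsubsection]{Lemma}
\newtheorem{prop}[subsubsection]{Proposition}
\theoremstyle{remark}
\newtheorem{aremark}[subsection]{Remark}

\newcommand{\A}{\mathbb A}
\newcommand{\B}{\mathbb B}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\X}{\mathbb X}
\newcommand{\Z}{\mathbb Z}
\newcommand{\m}{\mathfrak m}
\newcommand{\p}{\mathfrak p}
\newcommand{\cA}{\mathcal A}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\sG}{\mathscr G}
\newcommand{\sS}{\mathscr S}
\newcommand{\sU}{\mathscr U}
\newcommand{\tor}{\mathrm{tor}}
\newcommand{\Ha}{\mathrm{Ha}}
\newcommand{\KS}{\mathrm{KS}}
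\newcommand{\Frob}{\mathrm{Frob}}
\newcommand{\pr}{\mathrm{pr}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Spa}{Spa}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title[Generic cohomology via the Lefschetz theorem]
{On the generic part of the cohomology of unitary Shimura varieties, via the Lefschetz hyperplane theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short proof of the theorem of Caraiani and Scholze that the generic part of the mod $\ell$ cohomology of the Shimura varieties for $\mathrm U(n,n)$ vanishes below the middle degree. The proof works for every $\ell$, and uses no perfectoid spaces, Igusa varieties, trace formulas or local Langlands correspondence.

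The geometric result behind it is that a local system which detects generic representations has no cohomology on a $p$-adic tube around the non-ordinary locus. This tube contains a general hyperplane section, so the Lefschetz theorem applies.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The aim of this paper is to reprove, with classical tools, the vanishing theorem of Caraiani--Scholze \cite{CS24} for the torsion cohomology of non-compact unitary Shimura varieties. We first recall what the theorem is used for, and what has gone into its proofs so far.

The locally symmetric spaces for $\GL_n$ over a CM field appear in the boundary of the Shimura varieties for $\mathrm U(n,n)$. The theorem allows one to compare generic torsion classes on this boundary with cohomology in characteristic zero, and this is the starting point of the local-global compatibility and potential automorphy results of \cite{ACC}. It was preceded by results of Boyer \cite{Boyer} and Caraiani--Scholze \cite{CS17} for compact Shimura varieties. The proofs that we know of follow three routes.
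\begin{enumerate}
\item The original proof describes the fibers of the Hodge--Tate period map by compactified Igusa varieties, deduces a semiperversity theorem, and studies the cohomology of Igusa varieties with the trace formula.
\item Koshikawa \cite{Kos} keeps the semiperversity theorem. He replaces the last step by the work of Fargues--Scholze \cite{FS} and its comparison \cite{HKW} with the classical local Langlands correspondence. This route is developed further by Hamann--Lee \cite{HL}, and is made quantitative by A'Campo--Hevesi--Thorne--Whitmore \cite{AHTW}.
\item Yang--Zhu \cite{YZ} use Igusa stacks and the unipotent categorical local Langlands correspondence. They treat all Shimura varieties of abelian type, for $\ell$ larger than the Coxeter number.
\end{enumerate}
Each of these cuts the cohomology along Newton strata and attaches Langlands parameters to the pieces. We will instead detect genericity by a single character of a congruence subgroup, and compute the corresponding local system on small polydiscs by Kummer theory.

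\subsubsection*{Locally symmetric spaces}
Let $F$ be a CM field containing an imaginary quadratic field $F_0$, let $F^+$ be its maximal totally real subfield, and let $n\geq 1$. Give $V=F^{2n}$ the split skew-hermitian form, and choose an $\cO_F$-lattice $L\subset V$ that is self-dual for the trace of this form to $\Q$. Let $G/\Z$ be the group of $\cO_F$-linear isometries of $L$, and $X$ the symmetric space of $G(\R)=\mathrm U(n,n)^{[F^+:\Q]}$. For a neat compact open subgroup $K\subset G(\A_f)$, the quotient
\[
X_K=G(\Q)\backslash (X\times G(\A_f)/K)
\]
is a complex manifold of dimension $d=[F^+:\Q]n^2$.

Fix a prime $\ell$ and put $k=\overline\F_\ell$. Suppose that $K=\prod_pK_p$, and let $S$ be a finite set of primes containing $\ell$, the primes ramified in $F$, and those with $K_p\neq G(\Z_p)$. Let $\T^S$ be the tensor product of the algebras $\Z[G(\Q_p)/\!/G(\Z_p)]$ over the primes $p\notin S$ that split in $F_0$. If $\p$ is a prime of $F_0$ above such a $p$, then $G(\Q_p)=\prod_{v|\p}\GL_{2n}(F_v)$. Write $T_{i,v}\in\T^S$ for the double coset of the diagonal matrix in $\GL_{2n}(F_v)$ having $i$ entries equal to a uniformizer and the others equal to $1$, and put
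\[
P_v(t)=\sum_{i=0}^{2n}(-1)^i\,|\cO_F/v|^{i(i-1)/2}\,T_{i,v}\,t^{2n-i}.
\]
Let $\m\subset\T^S$ be a maximal ideal in the support of $H^*(X_K,\F_\ell)$, and $\theta:\T^S\to k$ a homomorphism with kernel $\m$. There is a continuous semisimple representation $\overline\rho_\m:\Gal(\overline F/F)\to\GL_{2n}(k)$, unramified outside $S$, such that $\overline\rho_\m(\Frob_v)$ has characteristic polynomial $\theta(P_v)$ for all $v$ as above; see \cite{Sch} and \cite[\S2.3]{ACC}. We call $\lambda_1,\dots,\lambda_{2n}\in k^\times$ \emph{$p$-generic} if $\lambda_i\neq p\lambda_j$ whenever $i\neq j$.

\begin{theorem}\label{thm:main}
Suppose that some prime $p\neq\ell$ splits completely in $F$, and that for every $v|p$ the representation $\overline\rho_\m$ is unramified at $v$ with $p$-generic Frobenius eigenvalues. Then
\begin{enumerate}
\item $H^i(X_K,\F_\ell)_\m=0$ for $i<d$;
\item $H^i_c(X_K,\F_\ell)_\m=0$ for $i>d$.
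\end{enumerate}
\end{theorem}

\begin{aremark}
This is \cite[Theorem 1.1]{CS24} without its two further hypotheses, that $F^+\neq\Q$ and that $\overline\rho_\m$ has length at most $2$. These were first removed in \cite{Kos}. We use $\overline\rho_\m$ only to pass from one prime $p$ to infinitely many.
\end{aremark}

\begin{aremark}
No result of \cite{CS17} or \cite{CS24} is used. Our inputs are the compactifications of the Shimura variety at a prime of good reduction, Serre--Tate theory, the Hodge--Tate sequence of a single $p$-divisible group, the foundations of \'etale cohomology of rigid spaces, the Lefschetz hyperplane theorem, and the irreducibility criterion for principal series of $\GL_{2n}(\Q_p)$. Each is stated where it is needed.
\end{aremark}

\subsubsection*{Shimura varieties}
We deduce Theorem~\ref{thm:main} from a statement in which no Hecke operators appear. Write $K(N)\subset G(\widehat\Z)$ for the principal congruence subgroup of level $N$. Let $N\geq3$, and let $p\nmid 2\ell N$ split completely in $F$, so that $G(\Z_p)=\prod_{v|\p}\GL_{2n}(\Z_p)$. The letter $q$ will always denote a power of $p$ greater than $1$, and $K_p(q)\subset G(\Z_p)$ the principal congruence subgroup of level $q$. Let $\xi_0$ be the upper triangular nilpotent Jordan block of size $2n$. Choose an injective character $\psi:\Z/q^2\to k^\times$, and define a character
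\[
\psi_q:K_p(q^3)/K_p(q^5)\to k^\times,\qquad
\psi_q(1+q^3x)=\psi\Big(\sum_{v|\p}\tr(\xi_0x_v)\Big).
\]

\begin{theorem}\label{thm:character}
If $q$ is large enough, then $\psi_q$ does not occur in $H^i(X_{K(Nq^5)},k)$ for $i<d$.
\end{theorem}

Every unramified principal series contains $\psi_q$, and one with generic parameter is irreducible. This is how Theorem~\ref{thm:main} will follow.

To prove Theorem~\ref{thm:character}, we regard the $\psi_q$-eigenspace as the cohomology of a local system $\cL_q$ on the Shimura variety of level $N$. Let $h$ be a lift to characteristic zero of a power of the Hasse invariant, and let $Y$ be the locus $|h|\leq|p|$ in the Shimura variety over $\C_p$, points of bad reduction included. Precise definitions are in Section~\ref{sec:prep}. Our main geometric result is the following.

\begin{theorem}\label{thm:acyclic}
If $q$ is large enough, then $R\Gamma(Y,\cL_q)=0$.
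\end{theorem}

As $Y$ contains a general hyperplane section, the cohomology of $\cL_q$ in degrees below $d$ injects into that of $Y$, and so it vanishes.

Here is the idea of the proof of Theorem~\ref{thm:acyclic}. Take a polydisc of radius $|q^4|$ around a point $y$, with coordinates $t_1,\dots,t_d$. On it, $\cL_q$ is a sum of Kummer sheaves indexed by conjugates $\xi$ of $\xi_0$, obtained by taking a $q^2$-th root of a unit $1-q\sum a_it_i+\cdots$. Such a sheaf is acyclic unless the $a_i$ all vanish modulo $q$. The $a_i$ turn out to measure the failure of $\xi$ to preserve the Hodge--Tate filtration at $y$. Now a regular nilpotent endomorphism preserves only one subspace of dimension $n$. That subspace is $\Q_p$-rational, and a rational Hodge--Tate filtration forces $y$ to be ordinary. So for large $q$, the sheaf $\cL_q$ is acyclic on each of these polydiscs in $Y$, and this implies that it is acyclic on $Y$.

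\subsubsection*{Organization}
Section~\ref{sec:prep} collects the background, and ends with the deduction of Theorems~\ref{thm:character} and~\ref{thm:main} from Theorem~\ref{thm:acyclic}. Section~\ref{sec:local} is local: it computes the monodromy of a $p$-divisible group over a small polydisc. In Section~\ref{sec:tube} we apply this computation to the Shimura variety and prove Theorem~\ref{thm:acyclic}.

\subsubsection*{Acknowledgments}
Several ideas are borrowed. That generic cohomology is governed by the ordinary locus is the insight of \cite{CS17} and \cite{Boyer}. Characters like $\psi_q$ are used by Rodier \cite{Rod} and M\oe glin--Waldspurger \cite{MW} to detect Whittaker models. The lifting of torsion points in \S\ref{sec:pdiv} and \S\ref{sec:monodromy} follows Drinfeld and Katz \cite{Katz}. Proposition~\ref{prop:monodromy} is a finite-level relative of the description of the geometric Sen operator by the Kodaira--Spencer map, due to Pan \cite{Pan} and Rodr\'iguez Camargo \cite{RC}. Level structures over small balls around CM points have been computed, for other purposes, by Boyarchenko--Weinstein \cite{BW} and Takaya \cite{Tak}. Proposition~\ref{prop:nonzero} is a variant of Scholze's observation \cite[\S3.3]{Sch} that points with nearly rational Hodge--Tate period are nearly ordinary.

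\section{Preliminaries and the main argument}\label{sec:prep}

In this section we introduce the objects of Theorem~\ref{thm:acyclic}, and show that it implies the other two theorems. Except in the proof of Theorem~\ref{thm:main}, we fix $N$, $p$ and $\p$ as in Theorem~\ref{thm:character}. Let $W=W(\overline\F_p)\subset\C_p$. We fix an isomorphism $\C_p\cong\C$, and trivialize Tate twists by a choice of roots of unity in $\C_p$. The letter $C$ denotes a complete algebraically closed extension of $\C_p$.

\subsection{Shimura varieties}

Let $\sS/W$ be the moduli scheme of principally polarized abelian schemes $\cA$ with an action of $\cO_F$ and a principal level $N$ structure of type $L$, where the Rosati involution induces complex conjugation and $\Lie\cA$ is locally free of rank $n$ over $\cO_F\otimes\cO_\sS$. It is smooth and quasi-projective of relative dimension $d$; see \cite[\S1.4.1]{Lan}. Let $\sS_q\to\sS_{\C_p}$ be the finite \'etale $G(\Z/q^5)$-torsor that parametrizes a basis of the $q^5$-torsion of $\cA[v^\infty]$ for each $v|\p$.

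A pair $(x,g)\in X\times G(\A_f)$ defines the torus $V_\R/(V\cap g\widehat L)$, with complex structure given by $x$, polarization given by the form, and level structures given by $g$. An isomorphism between two such objects comes from an isometry of $V$, and their deformations come from moving $x$. Hence $X_{K(N)}$ is a union of components of $\sS(\C)$, and $X_{K(Nq^5)}$ is its preimage in $\sS_q(\C)$.

Let $\cL_q$ be the $\psi_q$-eigenspace of $K_p(q^3)$ in the direct image of $k$ along $\sS_q\to\sS_{\C_p}$. Since $K_p(q^3)$ is pro-$p$, the $\psi_q$-eigenspace in $H^i(X_{K(Nq^5)},k)$ is a summand of $H^i(\sS_{\C_p},\cL_q)$. In statements about \'etale cohomology, we tacitly replace $k$ by a finite subfield containing the values of $\psi$.

\subsection{Compactifications}

Recall that a $1$-motive $M=[\gamma:\Lambda\to J]$ is a homomorphism from a lattice to an extension $J$ of an abelian scheme by a torus $J^{\mathrm t}$. Its torsion groups are the sheaves
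\begin{equation}\label{eq:torsion}
M[m]=\{(\lambda,x)\in\Lambda\times J:\gamma(\lambda)=mx\}\big/\{(m\lambda,\gamma(\lambda)):\lambda\in\Lambda\}.
\end{equation}
The $p$-divisible group $M[p^\infty]$ is an extension of $\Lambda\otimes\Q_p/\Z_p$ by $J[p^\infty]$.

\begin{thm}[Faltings--Chai, Lan]\label{thm:compact}
There is a smooth projective $W$-scheme $\sS^\tor$ containing $\sS$ as the complement of a relative divisor with strict normal crossings. The scheme $\cA$ extends to a semi-abelian scheme with $\cO_F$-action over $\sS^\tor$, and the following hold.
\begin{enumerate}
\item There is a map $\pi:\sS^\tor\to\sS^*$ to a flat projective $W$-scheme, which is an open immersion on $\sS$ and satisfies $\pi_*\cO=\cO$. The line bundle $\omega=\det\omega_\cA$ is the pullback of an ample line bundle on $\sS^*$, also denoted $\omega$.
\item The scheme $\sS^\tor$ is a finite union of locally closed strata $Z$. Attached to each is a torsor $\Xi\to\Xi_0$ under a split torus $E$, with $\Xi_0$ smooth over $W$. The scheme $\Xi$ is a moduli space of principally polarized $1$-motives $M=[\gamma:\Lambda\to J]$ with $\cO_F$-action and level $N$ structure. In particular, a tangent vector to $\Xi$ along which $M$ with its polarization and $\cO_F$-action is constant is zero. Here $\Lambda$ and $J^{\mathrm t}$ are constant, and $J$ comes from $\Xi_0$. Translation by a point $\tau$ of $E$ adds to $\gamma$ an $\cO_F$-linear map $\gamma_\tau:\Lambda\to J^{\mathrm t}$ depending only on $\tau$.
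\item There is a smooth affine torus embedding $\Xi\subset\Xi(\sigma)$ over $\Xi_0$ whose completion along its closed stratum is isomorphic to the completion of $\sS^\tor$ along $Z$. Over this formal scheme, $\cA\cong J$. If $\Spf B$ is an affine open subset of it, then $\sS$ and $\Xi$ have the same preimage in $\Spec B$, and over this preimage $\cA[m]\cong M[m]$ for all $m$. These isomorphisms are $\cO_F$-linear.
\end{enumerate}
For the open stratum, $\Xi=\Xi(\sigma)=\sS$ and $M=[0\to\cA]$.
\end{thm}

\begin{proof}
See \cite[Theorems 6.4.1.1, 7.2.4.1 and 7.3.3.4]{Lan}, for a smooth projective cone decomposition. The charts $\Xi$ are constructed in \cite[\S6.2]{Lan}, and the torsion points are described in \cite[Ch.~III, \S\S5, 7]{FC} and \cite[\S4.5]{Lan}. For the translation of degeneration data into $1$-motives, see \cite[\S1]{Mad}.
\end{proof}

The Hasse invariant of a semi-abelian scheme or a $p$-divisible group in characteristic $p$ is the determinant of Verschiebung on invariant differentials. It depends only on the formal group. For an object over $\cO_C$, we regard it as an element of $\cO_C/p$, defined up to a unit. For $\cA$, it is a section $\Ha$ of $\omega^{p-1}$ on the special fiber of $\sS^\tor$.

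\begin{lem}\label{lem:hasse}
For some $r\geq1$, the bundle $\omega^{r(p-1)}$ is very ample on $\sS^*$ and has a section $h$ with $\pi^*h\equiv\Ha^r\bmod p$.
\end{lem}

\begin{proof}
The fibers of $\pi$ are geometrically connected. So, on special fibers, the finite part of its Stein factorization is a universal homeomorphism. Hence some $\Ha^{p^j}$ comes from the special fiber of $\sS^*$. By Serre vanishing, all high powers of that section lift to $\sS^*$.
\end{proof}

We fix $r$ and $h$, independently of $q$. Let $Y$ be the open subspace $\{|h|\leq|p|\}$ of the adic space attached to the variety $\sS_{\C_p}$, where $|h|$ is measured in local generators of $\omega$ on $\sS^\tor$.

\subsection{$p$-divisible groups}\label{sec:pdiv}

Let $\X$ be a $p$-divisible group over $\cO_C$. Its Tate module is $T=\Hom(\X^\vee,\mu_{p^\infty})$, with dual $T^*=\Hom(\X,\mu_{p^\infty})$. Differentiating these homomorphisms gives maps
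\begin{equation}\label{eq:HT}
0\to\Lie\X\xrightarrow{\ \beta\ }T\otimes\cO_C\xrightarrow{\ \alpha\ }\omega_{\X^\vee}\to0,
\end{equation}
where $\alpha(e)=de$ for $e\in T$, and $f\circ\beta=df$ for $f\in T^*$. This is the Hodge--Tate sequence. It is exact after inverting $p$, by \cite{Tate} and, for general $C$, \cite[\S II.1]{Far}.

We also need to describe first-order deformations in terms of $\alpha$. Let $B$ be a ring killed by $m=q^5$, let $I\subset B$ be an ideal of square zero, and let $\sG_0$, $\sG_1$ be $p$-divisible groups over $B$ that are identified modulo $I$. For a $B$-algebra $B'$, the map $\sG_1(B')\to\sG_1(B'/IB')$ is surjective with kernel $\Lie\sG_0\otimes IB'$ \cite[Ch.~II, \S3.3]{Mes}, and this kernel is killed by $m$. So we get a homomorphism
\[
\tilde m:\sG_0\to\sG_1
\]
by reducing a point modulo $I$, lifting it to $\sG_1$, and multiplying by $m$. On the flat group scheme $\sG_0[m]$, this is a homomorphism to the quasi-coherent sheaf $\Lie\sG_0\otimes I$. Every homomorphism from $\sG_0[m]$ to a quasi-coherent sheaf is obtained from $\alpha:\sG_0[m]\to\omega_{\sG_0^\vee}$, $e\mapsto de$, by composing with a unique linear map \cite[Ch.~IV, \S1]{Mes}. Thus
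\begin{equation}\label{eq:class}
\tilde m(e)=\delta(\alpha(e))\qquad(e\in\sG_0[m])
\end{equation}
for a unique linear map $\delta:\omega_{\sG_0^\vee}\to\Lie\sG_0\otimes I$. We call $\delta$ the \emph{class} of $\sG_1$ relative to $\sG_0$. It is functorial in $(B,I)$ and compatible with products. If $\delta=0$, then $\tilde m$ is divisible by $m$, and the quotient is an isomorphism $\sG_0\cong\sG_1$ lifting the given one.

Finally, let $\sG$ be a $p$-divisible group over a smooth $W$-scheme $\Xi$, with tangent bundle $\Theta_\Xi$. Comparing the two pullbacks of $\sG$ to the first-order neighborhood of the diagonal, modulo $m$, gives the Kodaira--Spencer map
\[
\KS:\Theta_\Xi/m\to\underline{\Hom}(\omega_{\sG^\vee},\Lie\sG)/m.
\]
By functoriality, if $y_0,y_1\in\Xi(B)$ agree modulo $I$, then the class of $y_1^*\sG$ relative to $y_0^*\sG$ is $\KS(y_1-y_0)$.

\subsection{Generic spherical vectors}

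We call a $k$-valued character $\theta$ of the spherical Hecke algebra of $G(\Q_p)$ \emph{generic} if the roots of $\theta(P_v)$ are $p$-generic for all $v|\p$. We will use the following criterion \cite[Th\'eor\`eme B]{MS}, valid for all $\ell\neq p$: if $\chi_1,\dots,\chi_{2n}$ are smooth $k$-valued characters of $\Q_p^\times$ with $\chi_i\neq\chi_j|\cdot|$ for all $i\neq j$, then the normalized principal series $\chi_1\times\dots\times\chi_{2n}$ is irreducible.

\begin{lem}\label{lem:rep}
Let $\mathcal V$ be a smooth $k$-representation of $G(\Q_p)$. If $\mathcal V$ has a nonzero $G(\Z_p)$-fixed vector $x$ on which the spherical Hecke algebra acts by a generic character $\theta$, then $\psi_q$ occurs in $\mathcal V$ for every $q$.
\end{lem}

\begin{proof}
We may assume that $x$ generates $\mathcal V$. Let $P=DU$ be the upper triangular Borel subgroup of $G(\Q_p)$, with $D$ diagonal and $U$ unipotent. Write $D_0$, $U_0$ for their intersections with $G(\Z_p)$, and $\mathrm{Iw}$ for the standard Iwahori subgroup.

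We first recall Casselman's argument that $x$ has nonzero image in the coinvariants $\mathcal V_U$. Otherwise, $x$ is killed by averaging over all large compact open subgroups of $U$. For $t\in D$ sufficiently dominant, this gives
\[
[\mathrm{Iw}\,t\,\mathrm{Iw}]\,x=t\sum_{u\in t^{-1}U_0t/U_0}ux=0.
\]
But $[\mathrm{Iw}\,t\,\mathrm{Iw}]$ is invertible, by the Iwahori--Matsumoto relations and because $p\in k^\times$.

Since $G(\Q_p)=PG(\Z_p)$, the image of $x$ generates $\mathcal V_U$ over $k[D/D_0]$. So $\mathcal V_U$ has an unramified character $\chi$ as a quotient, and $x$ survives in it. Frobenius reciprocity gives a map $\mathcal V\to\Ind_P^{G(\Q_p)}\chi$ taking $x$ to a nonzero spherical vector. Write the target as $\bigotimes_v(\chi_{v,1}\times\dots\times\chi_{v,2n})$. By the Satake formula, the roots of $\theta(P_v)$ are the $p^{n-1/2}\chi_{v,i}(p)$. Hence the target is irreducible, and the map is surjective.

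Both $\chi$ and $\psi_q$ are trivial on $P\cap K_p(q^3)$. So the function $bg\mapsto\chi(b)\psi_q(g)$ on $PK_p(q^3)$, extended by zero, is a $\psi_q$-eigenvector in the target. It lifts to one in $\mathcal V$ because $K_p(q^3)$ is pro-$p$.
\end{proof}

\subsection{The main argument}

We now grant Theorem~\ref{thm:acyclic}, which is proved in Section~\ref{sec:tube}.

\begin{proof}[Proof of Theorem~\ref{thm:character}]
We use the Lefschetz theorem in the following form \cite[Part II, \S1.2]{GM}. Suppose that a smooth complex variety of pure dimension $d$, not necessarily proper, maps with finite fibers to a projective space. Then restriction to the preimage of a general hyperplane is injective on cohomology in degrees below $d$.

Apply this to $\sS_q$ and the linear system $H^0(\sS^*_{\C_p},\omega^{r(p-1)})$. The subset $h+pH^0(\sS^*,\omega^{r(p-1)})$ is Zariski dense in this vector space, so it contains a general member $h'$. Let $H\subset\sS_{\C_p}$ be the zero locus of $h'$. Taking $\psi_q$-eigenspaces, we find that
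\[
H^i(\sS_{\C_p},\cL_q)\to H^i(H,\cL_q)=H^i(H^{\mathrm{ad}},\cL_q)
\]
is injective for $i<d$. The equality is the comparison between algebraic and analytic \'etale cohomology \cite[\S3.8]{Hub}. As $h'\equiv h\bmod p$, we have $H^{\mathrm{ad}}\subset Y$. So the map factors through $H^i(Y,\cL_q)$, which is zero for large $q$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We first vary the prime, as in \cite[\S4.3]{ACC}. Let $F'$ be the Galois closure over $\Q$ of the extension of $F(\zeta_\ell)$ cut out by $\overline\rho_\m$. The prime in the hypothesis is unramified in $F'$, and the hypothesis depends only on its Frobenius class in $\Gal(F'/\Q)$. By the Chebotarev density theorem,
\begin{equation}\label{eq:many}
\text{$\theta$ is generic at infinitely many primes that split completely in $F$.}
\end{equation}
We show that for any $\theta:\T^S\to k$ satisfying \eqref{eq:many}, the generalized $\theta$-eigenspace in $H^i(X_K,k)$ is zero for $i<d$. This gives (1).

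Consider pairs $(K',\Sigma)$, where $\Sigma\supset S$ is a finite set of primes and $K'\subset K$ is an open subgroup containing $\prod_{p\notin\Sigma}G(\Z_p)$. Let $H^i(K',\Sigma)$ be the generalized eigenspace of $\theta|_{\T^\Sigma}$ in $H^i(X_{K'},k)$. It can only grow when $\Sigma$ is enlarged. Let $i$ be the least degree in which some $H^i(K',\Sigma)$ is nonzero. We must show that $i\geq d$.

For any two pairs $(K'',\Sigma)$ and $(K',\Sigma)$ with $K''\subset K'$, the pullback
\begin{equation}\label{eq:inj}
H^i(K',\Sigma)\to H^i(K'',\Sigma)
\end{equation}
is injective. Indeed, after shrinking $K''$ we may assume that it is normal in $K'$. The Hochschild--Serre spectral sequence of $X_{K''}\to X_{K'}$ is $\T^\Sigma$-equivariant, and by the choice of $i$ its $\theta$-part has no rows below the $i$-th. So the source of \eqref{eq:inj} is the space of $K'/K''$-invariants in the target.

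In particular, $H^i(K(N),\Sigma)\neq0$ for some $N\geq3$ and some $\Sigma$. Choose a $\theta$-eigenvector $x$ in this space. Then use \eqref{eq:many} to choose an odd prime $p\notin\Sigma$, split completely in $F$, at which $\theta$ is generic. Consider the smooth representation
\[
\mathcal V=\varinjlim_j H^i(X_{K(Np^j)},k)
\]
of $G(\Q_p)$. By \eqref{eq:inj} for the set $\Sigma\cup\{p\}$, the image of $x$ in $\mathcal V$ is nonzero. It is a spherical vector with generic eigenvalues. By Lemma~\ref{lem:rep}, the character $\psi_q$ occurs in
$\mathcal V^{K_p(q^5)}=H^i(X_{K(Nq^5)},k)$
for every $q$. Theorem~\ref{thm:character} now gives $i\geq d$.

For (2), let $\theta^\vee$ be the composite of $\theta$ with the involution of $\T^S$ induced by $g\mapsto g^{-1}$. By Poincar\'e duality, the $\theta$-part of $H^i_c(X_K,k)$ is dual to the $\theta^\vee$-part of $H^{2d-i}(X_K,k)$. At a completely split prime $p$, passing to $\theta^\vee$ replaces each root $\lambda$ of $\theta(P_v)$ by $p^{2n-1}\lambda^{-1}$. So $\theta^\vee$ also satisfies \eqref{eq:many}, and (2) follows.
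\end{proof}

\section{$p$-divisible groups over small polydiscs}\label{sec:local}

\subsection{Statements}\label{sec:localstatements}

Let $R=\cO_C\langle t_1,\dots,t_d\rangle$, let $\B^d_C=\Spa(R[1/p],R)$ be the closed unit polydisc, and let $\Pi$ be the \'etale fundamental group of $\Spec R[1/p]$. The \emph{Kummer character} of $u\in R^\times$ is the character $\Pi\to\mu_{q^2}=\Z/q^2$ of the torsor $w^{q^2}=u$.

Let $\X$ be a $p$-divisible group over $\cO_C$, with $T$, $\alpha$, $\beta$ as in \eqref{eq:HT}. Let $\sG$ be a $p$-divisible group over $R$ that is identified with $\X_R$ modulo $q^4$. Over $R/q^5$, the class of $\sG$ relative to $\X$ can be written as $q^4\kappa$, with
\[
\kappa\in\Hom(\omega_{\X^\vee},\Lie\X)\otimes_{\cO_C}R/q.
\]
We prove three statements. The first computes the monodromy of $\sG[q^5]$ in terms of $\kappa$.

\begin{prop}\label{prop:monodromy}
There is a functorial isomorphism $T/q^3\cong\sG[q^3](R)$. Hence $\Pi$ acts on the geometric fiber of $\sG[q^5]$ by $1+q^3c$, for a homomorphism $c:\Pi\to\End(T/q^2)$. For every $\xi\in\End(T)$, the character $\tr(\xi c):\Pi\to\Z/q^2$ is the Kummer character of a unit $u$ with
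\[
u\equiv1-q\tr(\alpha\xi\beta\circ\kappa)\mod q^2.
\]
\end{prop}

The second says when such a character has no cohomology.

\begin{lem}\label{lem:kummer}
Let $u\in R$ satisfy $u\equiv1-q\sum_ia_it_i\bmod q^2$, where the $a_i\in\cO_C$ are not all divisible by $q$. Let $\cL$ be the rank one local system obtained by composing the Kummer character of $u$ with an injective character $\Z/q^2\to k^\times$. Then $R\Gamma(\B^d_C,\cL)=0$.
\end{lem}

The third controls the map $\alpha\xi\beta:\Lie\X\to\omega_{\X^\vee}$. We call $\xi\in\End(T)$ \emph{regular nilpotent} if it has matrix $\xi_0$ in some $\Z_p$-basis of $T$.

\begin{prop}\label{prop:nonzero}
Let $0<\epsilon\leq1$ be rational. If $q$ is large enough, in terms of $n$, $p$ and $\epsilon$ only, then the following holds for all $C$. Let $\X/\cO_C$ have height $2n$ and dimension $n$, and suppose that $p^\epsilon$ divides the Hasse invariant of $\X\times\X^\vee$. Then $\alpha\xi\beta\not\equiv0\bmod q$ for every regular nilpotent $\xi\in\End(T)$.
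\end{prop}

\subsection{Computation of the monodromy}\label{sec:monodromy}

Put $\sG(R)=\varprojlim_j\sG(R/p^j)$. For $a\geq1$, let $\sG_{(a)}$ be the kernel of the surjection $\sG(R)\to\sG(R/q^a)$. It consists of the points of the formal group of $\sG$ whose coordinates are divisible by $q^a$. The terms of degree $j$ in the logarithm of this formal group have coefficients in $j^{-1}R$. As $p$ is odd, it follows that the logarithm is an isomorphism $\sG_{(a)}\cong q^a\Lie\sG$, given in coordinates by the identity modulo $q^{2a}$. Therefore:
\begin{itemize}
\item[$(*)$] multiplication by $q^b$ is a bijection $\sG_{(a)}\to\sG_{(a+b)}$, and on the quotients $\sG_{(a)}/\sG_{(a+1)}=\Lie\X\otimes q^aR/q^{a+1}R$ it is multiplication by $q^b$ in $R$.
\end{itemize}

\begin{proof}[Proof of Proposition~\ref{prop:monodromy}]
Let $e\in T$, and write $e_a$ for its image in $\X[q^a](\cO_C)$. Choose $y\in\sG(R)$ lifting $e_5\in\X(R/q^4)=\sG(R/q^4)$. Then $q^5y\in\sG_{(4)}$, so $q^5y=q^3z$ for a unique $z\in\sG_{(1)}$. By \eqref{eq:class}, the image of $q^5y$ in $\sG_{(4)}/\sG_{(5)}$ is $q^4\kappa\alpha(e)$. So $(*)$ gives
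\begin{equation}\label{eq:z}
z=q\,\kappa\alpha(e)\quad\text{in }\ \sG_{(1)}/\sG_{(2)}.
\end{equation}
Put
\[
\iota(e)=q^2y-z\in\sG[q^3](R).
\]
Changing $y$ by $y'\in\sG_{(4)}$ changes $z$ by $q^2y'$. So $\iota(e)$ does not depend on $y$, and $\iota$ is additive and functorial. By construction,
\[
\iota(e)\equiv e_3\bmod q,\qquad q\,\iota(e)\equiv e_2\bmod q^2.
\]
By $(*)$ for $\X$, a torsion point of $\X$ that vanishes modulo $q$ is zero. Hence $\iota:T/q^3\to\sG[q^3](R)$ is injective. As $R$ is a domain, it is bijective by counting. This proves the first assertion.

Apply the same construction to $\sG^\vee$ and $f\in T^*$. It gives a homomorphism $\tilde f=q\,\iota(f):\sG[q^2]\to\mu_{q^2}$ over $R$ that agrees with $f$ modulo $q^2$. The roots of unity $\tilde f(q\,\iota(e))$ and $f(e_2)$ are congruent modulo $q^2$, hence equal. So $\tilde f$ corresponds to $f$ under our trivialization of $\sG[q^2]$ over $R[1/p]$.

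For $x\in\sG(R)$, let $\partial x$ be the $\sG[q^2]$-torsor $[q^2]^{-1}(x)$ over $R$. Its class is additive in $x$, and trivial for $x\in q^2\sG(R)$. By the definition of $c$, the group $\Pi$ acts on the geometric fiber of $\partial\iota(e)\subset\sG[q^5]$ by translation by $ce\in T/q^2$. Thus the matrix coefficient $f(ce):\Pi\to\Z/q^2$ is the character of the $\mu_{q^2}$-torsor
\[
\tilde f_*\,\partial\iota(e)\cong\tilde f_*\,\partial(-z).
\]
Now reduce modulo $q^2$. There $\sG=\X$, and $\tilde f$ is the restriction of $f:\X\to\mu_{p^\infty}$. So this torsor becomes the torsor of $q^2$-th roots of $f(-z)$. By \eqref{eq:z},
\[
f(-z)=1-q\,df(\kappa\alpha(e))=1-q\,f(\beta\kappa\alpha(e))\quad\text{in }R/q^2.
\]
A $\mu_{q^2}$-torsor is a line bundle with a trivialization of its $q^2$-th power, and a generator of a line bundle over $R/q^2$ lifts to a generator over $R$. So $f(ce)$ is the Kummer character of a unit congruent to $1-q\,f(\beta\kappa\alpha(e))$ modulo $q^2$.

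This is the claim for the endomorphism $\xi=f(\cdot)\,e$. Every $\xi$ is a sum of such endomorphisms, and we multiply the corresponding units.
\end{proof}

\subsection{Kummer sheaves}

\begin{proof}[Proof of Lemma~\ref{lem:kummer}]
Say that $|a_1|$ is the largest of the $|a_i|$, so $|a_1|>|q|$. Then $s=(1-u)/qa_1$ lies in $R$, and is congruent to $t_1+\sum_{i>1}(a_i/a_1)t_i$ modulo the topologically nilpotent element $q/a_1$. Hence $s,t_2,\dots,t_d$ are coordinates on $\B^d_C$. In these coordinates, the cover $w^{q^2}=u$ is $\Delta\times\B^{d-1}_C$, where
\[
\Delta=\{w:|w^{q^2}-1|\leq|qa_1|\}.
\]
If $w$ is at distance $\varrho$ from $\mu_{q^2}$, then
\[
|w^{q^2}-1|=\prod_{\zeta\in\mu_{q^2}}\max(\varrho,|1-\zeta|).
\]
This is an increasing function of $\varrho$. At $\varrho=|1-\zeta_p|$, which is the least distance between two points of $\mu_{q^2}$, its value is $|1-\zeta_p|\,|q^2|<|qa_1|$. So $\Delta$ is a disjoint union of closed discs, each of which is stable under $\mu_p$.

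A closed polydisc has the mod $\ell$ cohomology of a point. Therefore $\mu_p$ acts trivially on the cohomology of the cover. But the cohomology of $\cL$ is the eigenspace in it for a faithful character of $\mu_{q^2}$, so it is zero.
\end{proof}

\subsection{Nilpotent endomorphisms and ordinarity}

\begin{proof}[Proof of Proposition~\ref{prop:nonzero}]
We first show that $\alpha\xi\beta\neq0$. Let $e_1,\dots,e_{2n}$ be a basis of $T$ in which $\xi$ has matrix $\xi_0$. If $\alpha\xi\beta=0$, then by \eqref{eq:HT} the kernel of $\alpha$ on $T\otimes C$ is a $\xi$-stable subspace of dimension $n$. So it is spanned by $e_1,\dots,e_n$. These $n$ homomorphisms $\X^\vee\to\mu_{p^\infty}$ then have zero derivative. As $\cO_C$ has characteristic zero, they vanish on the formal group $(\X^\vee)^\circ$. Hence the \'etale quotient of $\X^\vee$ has height at least $n$. The connected part then has dimension $n$ and height at most $n$, so it is multiplicative. Thus $\X$ and $\X^\vee$ are ordinary and their Hasse invariants are units, contrary to the assumption.

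Uniformity follows by an ultraproduct argument. Suppose that for each $j\geq1$ there is a triple $(C_j,\X_j,\xi_j)$ as in the statement with $\alpha\xi_j\beta\equiv0\bmod p^j$. Choose a basis of $T_p\X_j$ in which $\xi_j$ has matrix $\xi_0$, and take the dual basis of $T_p\X_j^\vee$. For fixed $a$, the Hopf algebras of the $\X_j[p^a]$ are free of a rank independent of $j$. So their products define a $p$-divisible group over $\prod_j\cO_{C_j}$, for which the Lie algebra, the Hasse invariant, $\alpha$ and $\beta$ are computed factor by factor.

Normalize the absolute values by $|p|=p^{-1}$. A non-principal ultrafilter gives a multiplicative seminorm $(x_j)\mapsto\lim|x_j|$ on $\prod_j\cO_{C_j}$, and this is induced by a homomorphism to some $\cO_C$. Let $\X/\cO_C$ be the resulting $p$-divisible group. It has height $2n$ and dimension $n$, and $p^\epsilon$ divides the Hasse invariant of $\X\times\X^\vee$. The chosen bases give elements of $T_p\X$ and $T_p\X^\vee$ whose pairing matrix is the identity, so these are again bases. Let $\xi$ have matrix $\xi_0$ in this basis of $T_p\X$. The entries of $\alpha\xi\beta$ have absolute value at most $\lim|p^j|=0$. This contradicts the first paragraph.
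\end{proof}

\section{The cohomology of the non-ordinary tube}\label{sec:tube}

In this section we pass a small polydisc through each point of $Y$, and apply the results of Section~\ref{sec:local} to it.

\subsection{Statements}

A \emph{chart} is an affine open subset $\sU\subset\sS^\tor$ on which $\omega$ is trivial, with an \'etale map $(z_1,\dots,z_d):\sU\to\A^d_W$ such that the boundary is defined by $z_1\cdots z_a$, for some $0\leq a\leq d$. Denote $p$-adic completion by a hat, and let $t_1,\dots,t_d$ be coordinates on a second copy of $\A^d$. By \'etaleness, there is a unique map
\[
\phi:\widehat\sU\times\widehat\A^d\to\widehat\sU
\]
that is congruent to the first projection modulo $q^4$ and satisfies
\[
\phi^*z_i=z_i(1+q^4t_i)\quad(i\leq a),\qquad\phi^*z_i=z_i+q^4t_i\quad(i>a).
\]
It restricts to the identity on $t=0$. For $y\in\sU(\cO_C)$, write $\phi_y=\phi(y,\cdot)\in\sU(R)$. If the generic point of $y$ lies in $\sS$, then $\phi_y$ maps $\Spec R[1/p]$ into $\sS$. The next proposition places this polydisc in the setting of \S\ref{sec:localstatements}, even when $y$ has bad reduction.

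\begin{prop}\label{prop:model}
Let $y\in\sU(\cO_C)$ have its generic point in $\sS$. There are $p$-divisible groups $\X=\prod_{v|\p}\X_v$ over $\cO_C$ and $\sG=\prod_{v|\p}\sG_v$ over $R$, with factors of height $2n$ and dimension $n$, identified factor by factor modulo $q^4$, such that:
\begin{enumerate}
\item over $R[1/p]$, the group $\sG_v[q^5]$ is isomorphic to the $q^5$-torsion of $\phi_y^*\cA[v^\infty]$;
\item $\X\times\X^\vee$ and $y^*\cA$ have the same Hasse invariant;
\item $\kappa=\sum_it_i\kappa_i$, where $\kappa_1,\dots,\kappa_d$ is a basis of $\bigoplus_v\Hom(\omega_{\X_v^\vee},\Lie\X_v)/q$.
\end{enumerate}
\end{prop}

\subsection{Construction of the $p$-divisible group}

If $y$ has good reduction, we will take $\sG=\phi_y^*\cA[\p^\infty]$. In general, we first use the torus $E$ to move the polydisc to a place where the $1$-motive has good reduction.

\begin{proof}[Proof of Proposition~\ref{prop:model}]
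Let $x$ be the specialization of $y$, and apply Theorem~\ref{thm:compact} to the stratum containing $x$. Near $x$ we can write
\[
\Xi=\mathbb G_m^b\times\Xi_1\subset\A^b\times\Xi_1=\Xi(\sigma),
\]
where $\mathbb G_m^b\subset E$ acts on the first factor. Let $w_1,\dots,w_b$ be the coordinates on $\A^b$, and let $w_{b+1},\dots,w_d$ be \'etale coordinates on $\Xi_1$. Let $\Spf B$ be a small affine neighborhood of $x$ in the formal completion. As $\phi_y\equiv y\bmod q^4$, the point $\phi_y$ comes from a continuous map $B\to R$. We may thus regard it also as a point of $\Xi(\sigma)(R)$.

In $B$, each of $w_1,\dots,w_b$ is a unit times one of $z_1,\dots,z_a$. The $w_j$ and the $z_i$ give two bases of the differentials with logarithmic poles along the boundary. Let $(m_{ji})\in\GL_d(\cO_C)$ be the value at $y$ of the matrix expressing the first basis in the second. By Taylor's formula, modulo $q^8$ we have
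\begin{equation}\label{eq:taylor}
\begin{aligned}
\phi_y^*w_j/w_j(y)&\equiv1+q^4\textstyle\sum_im_{ji}t_i&&(j\leq b),\\
\phi_y^*w_j&\equiv w_j(y)+q^4\textstyle\sum_im_{ji}t_i&&(j>b).
\end{aligned}
\end{equation}
Put $\tau=(w_1(y),\dots,w_b(y))^{-1}\in E(C)$, and let $\phi'=\tau\cdot\phi_y\in\Xi(R[1/p])$. By \eqref{eq:taylor}, the point $\phi'$ lies in $\Xi(R)$. Let $y'\in\Xi(\cO_C)$ be its value at $t=0$. Then $\phi'\equiv y'\bmod q^4$, and
\begin{equation}\label{eq:tangent}
\phi'-y'=q^4\textstyle\sum_it_i\nu_i\quad\text{modulo }q^5
\end{equation}
for a basis $\nu_1,\dots,\nu_d$ of $y'^*\Theta_\Xi$. We define
\[
\sG_v=\phi'^*M[v^\infty],\qquad\X_v=y'^*M[v^\infty].
\]

For (1), note that over $R[1/p]$ the $1$-motives $\phi_y^*M$ and $\phi'^*M$ have the same $\Lambda$ and $J$. Their structure maps differ by $\gamma_\tau:\Lambda\to J^{\mathrm t}(C)$. Since $\Lambda$ is projective over $\cO_F$ and $J^{\mathrm t}(C)$ is divisible, we can write $\gamma_\tau=q^5\gamma'$ with $\gamma'$ an $\cO_F$-linear map. In the description \eqref{eq:torsion}, the map $(\lambda,x)\mapsto(\lambda,x+\gamma'(\lambda))$ is an $\cO_F$-linear isomorphism $\phi_y^*M[q^5]\cong\phi'^*M[q^5]$. Its source is $\phi_y^*\cA[q^5]$, by Theorem~\ref{thm:compact}(3).

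For (2), the polarization identifies $y'^*M[\bar v^\infty]$ with $\X_v^\vee$, so $y'^*M[p^\infty]=\X\times\X^\vee$. Its formal group is that of $y'^*J=y^*J$, and hence that of $y^*\cA$. This gives (2). It also shows that $\X_v$ and $\X_v^\vee$ both have dimension $n$, so that $\X_v$ has height $2n$.

For (3), we have $\kappa_i=\KS(\nu_i)\bmod q$ by \eqref{eq:tangent}, where
\[
\KS:y'^*\Theta_\Xi/q^5\to\bigoplus_{v|\p}\Hom(\omega_{\X_v^\vee},\Lie\X_v)/q^5
\]
is the Kodaira--Spencer map of $M[\p^\infty]$. Both sides are free of rank $d$, so it suffices to show that $\KS$ is injective over the residue field of $\cO_C$. Along a tangent vector in its kernel, each $M[v^\infty]$ with $v|\p$ is constant, by \S\ref{sec:pdiv}. Hence $M[p^\infty]$ is constant, together with its polarization and $\cO_F$-action. The Serre--Tate theorem for $1$-motives \cite{BM} says that, over an artinian local ring with perfect residue field of characteristic $p$, deforming a $1$-motive is equivalent to deforming its $p$-divisible group, compatibly with morphisms. So $M$ is constant with its polarization and $\cO_F$-action, and the tangent vector is zero by Theorem~\ref{thm:compact}(2).
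\end{proof}

\subsection{Acyclicity}

\begin{proof}[Proof of Theorem~\ref{thm:acyclic}]
Let $q$ be as in Proposition~\ref{prop:nonzero} for $\epsilon=1/(r[F^+:\Q])$. For a chart $\sU$, let $Y_\sU$ be the intersection of $Y$ with the generic fiber of $\widehat\sU$. As $\sS^\tor$ is proper, finitely many $Y_\sU$ cover $Y$, and an intersection of charts is again a chart. By the \v Cech spectral sequence, it is enough to show that $R\Gamma(Y_\sU,\cL_q)=0$.

The map $\phi$ preserves the complement of the boundary, and $\phi^*h\equiv h\bmod p$. So it induces a map $\phi:Y_\sU\times\B^d\to Y_\sU$, which has the section $t=0$. Hence $R\Gamma(Y_\sU,\cL_q)$ is a direct summand of
\[
R\Gamma(Y_\sU\times\B^d,\phi^*\cL_q)=R\Gamma(Y_\sU,R\pr_*\phi^*\cL_q),
\]
where $\pr$ is the first projection. We claim that $R\pr_*\phi^*\cL_q=0$. The higher direct images of a local system under a quasi-compact separated map are overconvergent, and their stalks at geometric points of rank one are the cohomology groups of the fibers; see \cite[\S3]{dJvdP} or \cite[\S\S2.6, 8.2]{Hub}. So it remains to show that
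\[
R\Gamma(\B^d_C,\phi_y^*\cL_q)=0\qquad\text{for all }y\in Y_\sU(C,\cO_C).
\]

Take $\X$ and $\sG$ as in Proposition~\ref{prop:model}, and $c$ as in Proposition~\ref{prop:monodromy}. A fiber of $\phi_y^*\cL_q$ consists of the functions on the set of tuples $\eta$ of bases of the $\sG_v[q^5]$ that transform by $\psi_q$ under $K_p(q^3)$. It is a sum of lines, one for each $K_p(q^3)$-orbit. The group $\Pi$ acts on bases by $1+q^3c$. So it preserves the line given by the orbit of $\eta$, and acts on it by $\psi(\tr(\xi c))^{-1}$. Here $\xi=(\xi_v)_v$, and $\xi_v\in\End(T_p\X_v)$ is a regular nilpotent element that has matrix $\xi_0$ modulo $q^2$ in the basis $\eta_v$.

By Proposition~\ref{prop:monodromy}, the character $\tr(\xi c)$ is the Kummer character of a unit
\[
u\equiv1-q\sum_ia_it_i\bmod q^2,\qquad a_i\equiv\tr(\alpha\xi\beta\circ\kappa_i)\bmod q.
\]
As $y\in Y$, we have $\Ha(y)^r=0$ in $\cO_C/p$. By Proposition~\ref{prop:model}(2), there is a $v$ such that $p^\epsilon$ divides the Hasse invariant of $\X_v\times\X_v^\vee$. By Proposition~\ref{prop:nonzero}, the $v$-component of $\alpha\xi\beta$ is nonzero modulo $q$. The trace pairing is perfect and the $\kappa_i$ form a basis, so some $a_i$ is not divisible by $q$. By Lemma~\ref{lem:kummer}, each of the lines is acyclic on $\B^d_C$, and hence so is $\phi_y^*\cL_q$.
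\end{proof}

\end{document}
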